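# Sharp Wasserstein rates for smooth densities that may vanish

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constants, the minimax rate for estimating an $s$-Hölder density on $[0,1]^d$ in the Wasserstein distance $W_p$, with no lower bound on the density. The result covers all $s>0$, $1<p<\infty$ and $d\ge1$, and closes the gap left by Niles-Weed and Berthet. The same duality argument removes the logarithm from the Fournier–Guillin bound for empirical measures in the critical dimension $d=2p\ge3$.

## 1. Introduction

Let $\Omega=[0,1]^d$, $s>0$, $L\ge1$ and $\ell=\lceil s\rceil-1$. Let $\mathcal F$ be the class of probability densities on $\Omega$ whose derivatives of order at most $\ell$ are bounded by $L$, and whose derivatives of order $\ell$ are $(s-\ell)$-Hölder with constant $L$. We observe $n$ independent samples, with empirical measure $\mu_n$.

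### Previous results

Niles-Weed and Berthet [8] proved that for densities bounded away from zero the minimax $W_p$ rate is $n^{-(1+s)/(d+2s)}$ when $d\ge3$. They also showed that the problem can be harder without that assumption. For densities that may vanish, they proved the lower bound
$$n^{-(1+s/p)/(d+s)}\vee n^{-1/(2p)}.$$
They matched it over Hölder classes only for **$s<1$ and $p\ge2$**, with an extra factor $\log n$ when $d-s=2p$.

To my knowledge, the problem has remained open for $s\ge1$ and for $1<p<2$, except where their estimator or the empirical measure already attains $n^{-1/(2p)}$. The recent paper [9] completes the case $p=1$, but assumes a density lower bound for $p>1$.

Without smoothness, Fournier and Guillin [3] proved $\mathbb E W_p^p(\mu_n,\mu)\le Cn^{-1/2}\log(1+n)$ when $d=2p$. They asked whether the logarithm can be replaced by its square root, which is necessary when $d=2$ [1]. Their bound is still the one quoted in [4].

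### New results

Put
$$\beta=\min\Big\{\frac12,\ \frac{p+s}{d+s},\ \frac{p(1+s)}{d+2s}\Big\}.$$

**Theorem 1.** Let $d\ge1$ and $s>0$. There is an estimator $\hat f_n\in\mathcal F$, not depending on $p$, such that for every $p\in(1,\infty)$ and $n\ge1$,
$$\sup_{f\in\mathcal F}\mathbb E\,W_p^p(\hat f_n,f)\le C(d,s,L,p)\,n^{-\beta}.$$
If $L\ge L_0(d,s)$, every estimator $\tilde\mu$ satisfies $\sup_{f\in\mathcal F}\mathbb E W_p(\tilde\mu,f)\ge cn^{-\beta/p}$. Hence
$$\inf_{\tilde\mu}\sup_{f\in\mathcal F}\mathbb E\,W_p(\tilde\mu,f)\asymp n^{-\frac1{2p}}+n^{-\frac{1+s/p}{d+s}}+n^{-\frac{1+s}{d+2s}}.$$

The upper bound is the new part. It has no logarithmic factor, even at the phase boundaries. For example, when $d=10$, $s=6$ and $p=2$, the rate is $n^{-1/4}$. The earlier results, combined with $W_2^2\le CW_1$, give $n^{-7/44}$.

**Theorem 2.** Let $d\ge3$ and $p=d/2$. Every probability measure $\mu$ on $\Omega$ satisfies
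$$\mathbb E\,W_p^p(\mu_n,\mu)\le C(d)\,n^{-1/2}.$$
The same order holds on $\mathbb R^d$ if $\mu$ has a finite moment of some order greater than $2p$.

This includes $W_2$ in dimension four. Two-point distributions show that the order is sharp.

The estimator in Theorem 1 uses $s$ and $L$, and no claim of computational efficiency is made.

### Method

The guiding idea comes from Tang and Yang [11], who study distribution regression on manifolds. They split each adversarial test function into a coarse part, treated in the ambient space, and a fine part, treated in local charts. They then minimize a weighted sum of adversarial losses.

We apply this split with the layers $\{f\approx2^{-js}\}$ in place of their manifolds, and with a cutoff that depends on the layer. Two further ingredients are needed.

* For $p>1$, $W_p$ is not an integral probability metric. Section 2 bounds it by a penalized adversarial loss.
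* The layers can be thin, cusped or disconnected. Section 4 gives them uniformly controlled charts.

### Notation

$\mathcal D_j$ is the partition of $\Omega$ into dyadic cubes of side $2^{-j}$. A dyadic cube $Q$ has side $r_Q$ and parent $\hat Q$. We write $|B|$ for Lebesgue measure, $h(B)=\int_Bh$, and $\langle h\rangle_B=h(B)/|B|$. Throughout, $p>1$ and $q=p/(p-1)$. Constants depend only on $d,s,L,p$ and on parameters indicated in the statements.

## 2. A dual bound

Call $(u,\varrho)$ an *admissible pair* if $u$ is Lipschitz on $\Omega$, $\varrho\ge0$ is $1$-Lipschitz, and $|\nabla u|\le\varrho^{p-1}$ Lebesgue-almost everywhere.

The next lemma is related to negative Sobolev bounds such as [10]. The additional information is that $\varrho$ is Lipschitz. The proof uses regularization by inf-convolution, as in [6].

**Lemma 3.** Let $\mu,\nu$ be probability measures on $\Omega$, and put $m=\mu+\nu$ and $\Delta=\mu-\nu$. For every $\lambda>0$ there is an admissible pair with
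$$W_p^p(\mu,\nu)\le C(p,\lambda)\Big(\int u\,d\Delta-\lambda\int\varrho^p\,dm\Big).$$

*Proof.* Put $c_p=3p2^p$, $a=2^p+c_p\lambda$ and $W=W_p^p(\mu+am,\nu+am)$.

We first show that $W_p^p(\mu,\nu)\le CW$. Let $\sigma_t=(1-t)\mu+t\nu$. If $\delta>0$ and $a\delta\le\min(t,1-t-\delta)$, then
$$\sigma_t-\delta(\mu+am)=\sigma_{t+\delta}-\delta(\nu+am)\ge0.$$
Leaving this common part in place gives $W_p^p(\sigma_t,\sigma_{t+\delta})\le\delta W$. Apply this between consecutive points of the sequence $\frac12(1+1/a)^{-l}$, $l\ge0$. The step sizes decrease geometrically, so the triangle inequality gives $W_p(\mu,\sigma_{1/2})\le CW^{1/p}$. The same holds for $\nu$.

Kantorovich duality provides continuous $\psi,\phi$ with $\psi(x)-\phi(y)\le|x-y|^p$ that attain $W$. With $e=\phi-\psi\ge0$,
$$W=\int\psi\,d(\mu+am)-\int\phi\,d(\nu+am)\le\int\psi\,d\Delta-a\int e\,dm.$$
Put $\Gamma(x,y)=e(y)+|x-y|^p$, so that $\psi(x)\le\psi(y)+\Gamma(x,y)$. Define
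$$\varrho(x)=\min_y\Gamma(x,y)^{1/p},\qquad \tilde u(x)=\min_y\{\psi(y)+2^p\Gamma(x,y)\}.$$
Then $\varrho$ is $1$-Lipschitz, $\varrho^p\le e$, $\tilde u$ is Lipschitz, and $\psi\le\tilde u\le\psi+2^pe$.

Fix $x$. Let $z$ attain the first minimum and $y$ the second. Then
$$2^p\big(\Gamma(x,y)-\varrho(x)^p\big)\le\psi(z)-\psi(y)\le e(y)+|z-y|^p\le2^{p-1}\big(\Gamma(x,y)+\varrho(x)^p\big).$$
Thus $|x-y|^p\le\Gamma(x,y)\le3\varrho(x)^p$. At an interior point of differentiability,
$$|\nabla\tilde u(x)|=p2^p|x-y|^{p-1}\le c_p\varrho(x)^{p-1}.$$
So $u=\tilde u/c_p$ and $\varrho$ form an admissible pair, and
$$W\le\int\tilde u\,d\Delta-(a-2^p)\int e\,dm\le c_p\Big(\int u\,d\Delta-\lambda\int\varrho^p\,dm\Big).\qquad\square$$

Write $\mathcal E=\int\varrho^p\,dm$. Since $\lambda$ is arbitrary, Lemma 3 has the following consequence:

$$\text{if }\int u\,d\Delta\le C\mathcal E+X\text{ for all admissible pairs, then }W_p^p(\mu,\nu)\le C'X.\tag{1}$$

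Given an admissible pair, call a dyadic cube *small* if $r_Q<\inf_Q\varrho$, and *large* otherwise. Subcubes of small cubes are small. For $Q\ne\Omega$ put
$$\delta_Q=|\langle u\rangle_Q-\langle u\rangle_{\hat Q}|,\qquad\gamma_Q=\big\langle(\varrho/r_Q)^{p-1}\big\rangle_{\hat Q}.$$

**Lemma 4.**

(a) $\operatorname{osc}_Qu\le C(\varrho(x)^p+r_Q^p)$ for every $x\in Q$.

(b) $\sum_{Q\text{ small}}\delta_Q\,m(Q)\le C\mathcal E$.

(c) For large $Q$, $\delta_Q\le Cr_Q^p\gamma_Q$ and $\gamma_Q\le C$. Moreover $\sum_{Q\text{ large}}|Q|\gamma_Q\le C$.

*Proof.* For $x\in Q$, the oscillation of $u$ on $Q$, or on $\hat Q$, is at most $Cr_Q(\varrho(x)+r_Q)^{p-1}$. This proves (a). For small $Q$ it gives $\delta_Q\le Cr_Q\varrho(x)^{p-1}$. The sides of the small cubes containing $x$ sum to at most $2\varrho(x)$, which proves (b).

The first claim in (c) is the $L^1$ Poincaré inequality on $\hat Q$. If $Q$ is large, then $\varrho\le Cr_Q$ on $\hat Q$. Hence $\gamma_Q\le C$, and since $p>1$,
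$$\sum_{Q\text{ large}}|Q|\gamma_Q\le\int_\Omega\ \sum_{j:\,2^j\varrho(x)\le C}(2^j\varrho(x))^{p-1}\,dx\le C.\qquad\square$$

## 3. Proof of Theorem 2

Take $\nu=\mu_n$ and any admissible pair. For a dyadic cube $R$, let $\xi_R$ be the sum of $|\Delta(Q)|$ over its children. Then
$$\mathbb E\xi_R\le2\mu(R),\qquad\mathbb E\xi_R^2\le2^d\mu(R)/n.\tag{2}$$
In particular, cubes $R$ with $\mu(R)=0$ can be ignored. The dyadic averages of $u$ converge uniformly to $u$. Telescoping them and using Lemma 4 gives
$$\int u\,d\Delta\le C\mathcal E+C\sum_{R\text{ large}}r_R\,\xi_R\,\langle\varrho^{p-1}\rangle_R.$$

The maximal small cubes $S$ partition $\{\varrho>0\}$. If $S$ meets a large cube $R$, then $S$ lies $l\ge1$ generations below $R$. Also $r_S<\varrho\le Cr_S$ on $S$, because the parent of $S$ is large. The last sum is therefore at most a constant times the sum, over such pairs $(R,S)$, of
$$2^{-l(p-1)}\,r_R^p\,\xi_R\,|S|/|R|.$$

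If $\xi_R|S|/|R|\le4^{-l}\mu(S)$, this term is at most $2^{-l}r_S^p\mu(S)$. These pairs contribute at most $\mathcal E$ in total. Every other pair satisfies
$$\frac{\mu(S)}{|S|}<\frac{\mu(R)}{2|R|}\qquad\text{or}\qquad\xi_R>\tfrac12\,4^{-l}\mu(R).$$
Let $\pi_l(R)$ be the fraction of all cubes $l$ generations below $R$ that satisfy the first inequality. This quantity is deterministic. We have $r_R^p=|R|^{1/2}$ and $(p-1)/2\ge1/4$. Summing the second alternative over $l$ and using (1),
$$W_p^p(\mu,\mu_n)\le C\sum_R|R|^{1/2}\xi_R\Big[\sum_{l\ge1}2^{-l(p-1)}\pi_l(R)+\min\Big\{1,\frac{\xi_R}{\mu(R)}\Big\}^{1/4}\Big].\tag{3}$$

Put $\alpha(R)=\sqrt{|R|\mu(R)}$. By Cauchy–Schwarz, $\alpha$ sums to at most $1$ over any disjoint family.

*The first term.* Let $S$ now range over all cubes $l$ generations below $R$. The ratios $x_S=\mu(S)|R|/(\mu(R)|S|)$ have average $1$, so
$$\alpha(R)-\sum_S\alpha(S)=\tfrac12\alpha(R)\operatorname{avg}_S(1-\sqrt{x_S})^2\ge c\,\alpha(R)\pi_l(R).$$
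Summing over all $R$, the left side telescopes to at most $l$. Thus $\sum_R\alpha(R)\pi_l(R)\le Cl$. By (2), the first term of (3) has expectation at most $Cn^{-1/2}\sum_ll\,2^{-l(p-1)}\le Cn^{-1/2}$.

*The second term.* By (2) and Jensen's inequality, its expectation is at most
$$Cn^{-1/2}\sum_R\alpha(R)\min\{n\mu(R),\,(n\mu(R))^{-1}\}^{1/8}.$$
For $h\in\mathbb Z$, consider the family of cubes with $2^{h-1}<n\mu(R)\le2^h$. Each maximal member contains at most one member of each generation, and the maximal members are disjoint. So $\alpha$ sums to at most $C$ over this family. The display is therefore at most $Cn^{-1/2}\sum_h2^{-|h|/8}$. This proves the theorem on $\Omega$.

*Unbounded support.* Let $B_0=(-1,1]^d$ and $B_l=2^lB_0\setminus2^{l-1}B_0$. Step 2 of the proof of [3, Lemma 5] gives
$$W_p^p(\mu,\nu)\le C\sum_{l\ge0}2^{lp}\Big(|\mu(B_l)-\nu(B_l)|+\big(\mu(B_l)\wedge\nu(B_l)\big)W_p^p(\mu^l,\nu^l)\Big),$$
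where $\mu^l,\nu^l$ are the conditional laws on $B_l$, rescaled into $B_0$. Condition on the number of observations in each $B_l$ and apply the compact case. This yields
$$\mathbb EW_p^p(\mu,\mu_n)\le Cn^{-1/2}\sum_l2^{lp}\mu(B_l)^{1/2}.$$
The series converges under the moment assumption. $\square$

## 4. Poincaré cells for semialgebraic sets

Let $\mathcal S(K)$ be the class of sets $\bigcup_{i\le K}\bigcap_{j\le K}\{P_{ij}\ast_{ij}0\}$, where the $P_{ij}$ are polynomials of degree at most $K$ and each $\ast_{ij}$ is $>$ or $=$. This class is invariant under invertible affine maps and consists of finitely many semialgebraic families.

We use the following form of the L-regular decomposition theorem with parameters, due to Kurdyka and Parusiński [5, Proposition 1.4].

> For $d\ge2$ and every $K$ there are $K'$ and $C$ with the following property. Up to a null set, each bounded $A\in\mathcal S(K)$ in $\mathbb R^d$ is the disjoint union of at most $K'$ subsets which, each in suitable orthonormal coordinates, have the form
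> $$\{(y,t):y\in A',\ \varphi_-(y)<t<\varphi_+(y)\}.$$
> Here $A'\subset\mathbb R^{d-1}$ is open, and $\varphi_-<\varphi_+$ are $C^1$ functions with $|\nabla\varphi_\pm|\le C$ and graphs in $\mathcal S(K')$.

A Poincaré inequality for a fixed subanalytic domain is proved in [13]. We need uniform constants, and obtain them by allowing countably many pieces.

**Lemma 5.** For every $K_0$ there is $K_1=K_1(d,K_0)$ with the following property. If $A\in\mathcal S(K_0)$ lies in a cube $Q$, then up to a null set $A$ is a countable disjoint union of open subsets $B\in\mathcal S(K_1)$, called its *cells*, such that
$$\sum_B(|B|/|Q|)^\kappa\le C_\kappa\quad\text{for every }\kappa>0,\tag{4}$$
$$\int_B|u-\langle u\rangle_B|^q\le Cr_Q^q\int_B|\nabla u|^q\quad\text{for every Lipschitz }u.\tag{5}$$
The constants depend only on $d$, $K_0$, and $\kappa$ or $q$.

*Proof.* Rescale so that $\operatorname{diam}Q=1$. We prove the following by induction on $d$, for all sets in $\mathcal S(K_0)$ of diameter at most $1$. There is a decomposition into cells of bounded complexity with $\sum|B|^\kappa\le C_\kappa$, in which each cell is the image of $(0,1)^d$ under a $C^1$ diffeomorphism $\Psi$ satisfying
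$$\|D\Psi\|\le C,\qquad\sup|\det D\Psi|\le2^{d-1}\inf|\det D\Psi|.$$

For $d=1$, the set is a union of boundedly many intervals and points.

For $d\ge2$, it suffices to treat one piece from the quoted theorem. Partition its base into the sets
$$A'_l=\{2^{-l-1}<\varphi_+-\varphi_-\le2^{-l}\},\qquad l\ge0.$$
By the Tarski–Seidenberg theorem, their complexity is bounded independently of $l$. Apply the induction hypothesis to each $A'_l$. Over a resulting cell $B'$ with chart $\Psi'$, take the cell $B$ with chart
$$\Psi(z,t)=\big(\Psi'(z),\ (1-t)\varphi_-(\Psi'(z))+t\varphi_+(\Psi'(z))\big).$$
The set $B$ has bounded complexity and $D\Psi$ is bounded. The Jacobian of $\Psi$ is that of $\Psi'$ multiplied by $(\varphi_+-\varphi_-)\circ\Psi'$, which varies by a factor of at most $2$. Finally $|B|\le2^{-l}|B'|$, so $\sum|B|^\kappa\le C_\kappa\sum_l2^{-l\kappa}$. This completes the induction.

For (5), apply the Poincaré inequality on $(0,1)^d$ to $u\circ\Psi$ and change variables. The Jacobian is constant up to a bounded factor, so it cancels from the two sides. This gives (5) with some constant in place of $\langle u\rangle_B$. Replacing that constant by the mean costs a factor of at most $2^q$. $\square$

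## 5. The estimator

By Taylor's theorem there is $\Lambda=\Lambda(d,s,L)\ge2L$ such that, for $f,g\in\mathcal F$, both $f+g$ and $f-g$ are within $\Lambda r_Q^s$ of polynomials of degree at most $\ell$ on each dyadic cube $Q$. Fix $T$ so large that
$$2^{-s}(T+\Lambda)+\Lambda\le T,\qquad2^{-s}(T-\Lambda)\ge5\Lambda,\tag{6}$$
and put $H=T+\Lambda$. Define
$$\epsilon_j=2^{-js},\qquad N_j=n2^{-j(d+s)},\qquad J=\Big\lfloor\frac{\log_2n}{d+s}\Big\rfloor,\qquad I_j=\Big\lfloor\frac{\log_2N_j}{d+2s}\Big\rfloor.$$
Indices range over $0\le j\le J$ and $0\le i\le I_j$. For $Q\in\mathcal D_{j+i}$, write
$$M=M_{j,i}=n\epsilon_j|Q|=N_j2^{-id}\ge1.$$
Put $w_{j,0}=1$, and $w_{j,i}=(1+I_j-i)^{-2}$ for $i\ge1$. Then $\sum_iw_{j,i}\le3$.

Let $K=K(d,s)$ be the constant specified in Step 1 of Section 6. Let $\mathcal B$ be the countable class of sets in $\mathcal S(K)$ defined by strict inequalities with rational coefficients. For an integer $k\ge3$, put $\theta=\frac12-\frac1k$. For $g\in\mathcal F$ and $Q\in\mathcal D_{j+i}$, define
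$$Z_{j,Q}(g)=M^{-1/k}\sup_B\frac{n\,|\mu_n(B)-g(B)|}{(1\vee n\epsilon_j|B|)^\theta}.$$
The supremum is over those sets $B=B'\cap Q$, with $B'\in\mathcal B$, **on which $g\le H\epsilon_j$**. Set
$$D_k(g)=\sum_{j=0}^J\sum_{i=0}^{I_j}w_{j,i}\sum_{Q\in\mathcal D_{j+i}}|Q|\,Z_{j,Q}(g)^k.$$

**Lemma 6.** Let $f\in\mathcal F$ be the true density, and let $g\in\mathcal F$ satisfy $\|f-g\|_\infty\le n^{-2}$. Then $\mathbb ED_k(g)\le C_k$, where $C_k$ depends only on $d,s,L,k$.

*Proof.* Fix $j$ and $Q$. Put $V=Q\cap\{f\le(H+1)\epsilon_j\}$ and $v=nf(V)$. Since $\epsilon_j\ge1/n$, every set in the supremum lies in $V$. These sets form a countable class whose VC dimension is bounded in terms of $d$ and $K$. Put
$$G(B)=n|\mu_n(B)-f(B)|,\qquad Y=\sup_B\frac{G(B)}{(1\vee nf(B))^\theta}.$$
Because $f(B)\le(H+1)\epsilon_j|B|$, we have $Z_{j,Q}(g)\le CM^{-1/k}Y+1/n$.

We claim that $\mathbb EY^k\le Cv$. If $v\le1$, this follows from $Y\le n\mu_n(V)+v$, since a binomial variable with mean $v\le1$ has $k$th moment at most $Cv$.

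Suppose $v>1$. For $1\le t\le v$, let $G_t=\sup\{G(B):nf(B)\le t\}$. The maximal inequality for VC classes [2, Corollary 5.1], with envelope $1_V$, gives
$$\mathbb EG_t\le C\Big(\sqrt{t\log(ev/t)}+\log(ev/t)\Big).$$
The summands are bounded by $1$, so the Hoffmann-Jørgensen inequality [7, Theorem 6.20] gives $\|G_t\|_{L^k}\le C(\mathbb EG_t+1)$. Also $Y\le2\sum_tt^{-\theta}G_t$, where $t$ runs over the numbers $2^{-l}v\ge1$ with $l\ge0$. Hence
$$\|Y\|_{L^k}\le C\sum_{l\ge0}(2^{-l}v)^{1/k}(1+l)\le Cv^{1/k},$$
which proves the claim.

It follows that $|Q|\,\mathbb EZ_{j,Q}(g)^k\le C\big(f(V)/\epsilon_j+|Q|/n\big)$. Summing,
$$\mathbb ED_k(g)\le C\int_\Omega\sum_j\frac f{\epsilon_j}\,1\{f\le(H+1)\epsilon_j\}+\frac{C(J+1)}n\le C,$$
because the sum inside the integral is geometric. $\square$

By the Arzelà–Ascoli theorem, $\mathcal F$ contains a finite $n^{-2}$-net $\mathcal F_n$ in the supremum norm. Define
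$$\hat f_n\in\operatorname*{argmin}_{g\in\mathcal F_n}D(g),\qquad D=\sum_{k\ge3}2^{-k}C_k^{-1}D_k,$$
breaking ties in a fixed order. This is a measurable minimum-distance estimator in the tradition of Yatracos [14].

## 6. The upper bound

**Proposition 7.** For each $p>1$ there is $k\ge3$ such that, for all $f,g\in\mathcal F$ and every sample,
$$W_p^p(f,g)\le Cn^{-\beta}\big(1+D_k(f)+D_k(g)\big).$$

This implies the upper bound in Theorem 1. Indeed, let $g\in\mathcal F_n$ be within $n^{-2}$ of the true density $f$. Then $D_k(\hat f_n)+D_k(g)\le CD(g)$, and $\mathbb ED(g)\le1$ by Lemma 6. So $\mathbb EW_p^p(\hat f_n,g)\le Cn^{-\beta}$. Finally, $W_p^p(g,f)\le C\|g-f\|_1\le Cn^{-2}$.

*Proof of Proposition 7.* Put
$$m=f+g,\qquad\Delta=f-g,\qquad\tau=n^{-\beta},\qquad\bar D=1+D_k(f)+D_k(g),$$
and $Z_{j,Q}=Z_{j,Q}(f)+Z_{j,Q}(g)$. By (1), it suffices to prove that every admissible pair satisfies
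$$\int u\Delta\le C\mathcal E+C\tau\bar D.\tag{7}$$

**Step 0: exponents.** Choose $b\in(1,2)$ with $b\le p$ and $p+bs\ge\beta(d+2s)$. If $p<2$, take $b=p$. If $p\ge2$, any $b$ close enough to $2$ works, because $(p+2s)/(d+2s)>\beta$. Indeed, this ratio exceeds $(p+s)/(d+s)$ when $p<d$, and is at least $1$ otherwise. Then choose $k\ge3$ so large that $b(1-\theta)<1$.

Since $\beta(d+s)\le p+s$ and $\beta\le\frac12$,
$$2^{-jp}\epsilon_jN_j^{-1/2}\le2^{-jp}\epsilon_jN_j^{-\beta}\le\tau.\tag{8}$$
Write $N_j=2^{(d+2s)x}$, so that $x\ge I_j$, and put $\sigma=(b/2-\beta)(d+2s)>0$. Then
$$\log_2\big(2^{-ip}M_{j,i}^{-b/2}N_j^\beta\big)=-\sigma(x-i)+i\big(\beta(d+2s)-p-bs\big)\le-\sigma(I_j-i).$$
Together with (8), this gives
$$2^{-(j+i)p}\epsilon_jM_{j,i}^{-b/2}\le C\tau\,w_{j,i}^p.\tag{9}$$

**Step 1: layers.** On each dyadic cube $Q$, choose a polynomial $P_Q$ of degree at most $\ell$ with $|m-P_Q|\le\Lambda r_Q^s$. Define
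$$U_j=\bigcup_{Q\in\mathcal D_j}\{x\in Q:P_Q(x)\le T\epsilon_j\},\qquad A_j=U_j\setminus U_{j+1}.$$
By (6), $\Omega=U_0\supset U_1\supset\cdots$, and
$$m\le H\epsilon_j\ \text{ on }U_j,\qquad m\ge5\Lambda\epsilon_j\ \text{ on }A_j.\tag{10}$$
The sets $A_0,\dots,A_{J-1},U_J$ partition $\Omega$.

For $Q\in\mathcal D_{j+i}$, the sets $U_j\cap Q$ and $A_j\cap Q$ belong to $\mathcal S(K_0)$ for some $K_0=K_0(d,s)$. Decompose each $A_j\cap Q$ into cells by Lemma 5. Fix $K$ so that $\mathcal S(K)$ contains the intersection of any two members of $\mathcal S(\max\{K_0,K_1,\ell\})$. This $K$ depends only on $d$ and $s$.

**Step 2: packing.** Call $Q\in\mathcal D_j$ *active* if $j<J$ and $Q$ meets $A_j$. We claim that
$$\sum_{Q\text{ active}}|Q|\le C,$$
where the sum is over all generations.

Let $Q\in\mathcal D_j$ be active. Then $S:=\sup_QP_Q\ge4\Lambda\epsilon_j$, while $P_Q\ge-\Lambda\epsilon_j$ on $Q$. Thus $S=\sup_Q|P_Q|$. Equivalence of norms on polynomials gives $|\nabla P_Q|\le C2^jS$ on $Q$. So for a large enough constant $i_0$, there is a subcube $Q^*\in\mathcal D_{j+i_0}$ of $Q$ on which $P_Q\ge S/2$, and hence $m\ge\Lambda\epsilon_j$.

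Take $i_0$ also to satisfy $H2^{-si_0}<\Lambda$. By (10), $Q^*$ contains no active cube, so it is disjoint from all active cubes of generation at least $j+i_0$. Each point therefore lies in at most $i_0$ of the cubes $Q^*$. Since $|Q|=2^{i_0d}|Q^*|$, the claim follows.

Every $Q\in\mathcal D_{j+i}$ that meets $A_j$ lies in an active cube of $\mathcal D_j$. Consequently
$$\sum_{j<J}\sum_{i=0}^{I_j}w_{j,i}X_{j,i}\le C\bar D,\qquad\text{where }X_{j,i}=\sum_{\substack{Q\in\mathcal D_{j+i}\\Q\cap A_j\ne\emptyset}}|Q|\,(1+Z_{j,Q}^k).\tag{11}$$

**Step 3: local estimates.** Fix $Q\in\mathcal D_{j+i}$. Write $Z=Z_{j,Q}$ and $a_B=|B|/|Q|$. Every $B\in\mathcal S(K)$ contained in $U_j\cap Q$ satisfies
$$|\Delta(B)|\le Z\,\epsilon_j|Q|\,M^{-1/2}\,(a_B\vee M^{-1})^\theta.\tag{12}$$
If $B=B'\cap Q$ with $B'\in\mathcal B$, this is the triangle inequality through $\mu_n(B)$, because both $f$ and $g$ are at most $H\epsilon_j$ on $B$. For general $B$, discard the null pieces that involve a nontrivial polynomial equation. Then approximate the remaining polynomials uniformly from below on $\Omega$ by rational ones. This approximates $B$ in measure from inside, and (12) passes to the limit.

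Now take disjoint sets $B\in\mathcal S(K)$ of positive measure, contained in $U_j\cap Q$ and satisfying (4). For $t\in\{1,b\}$,
$$\sum_Ba_B\,|\langle\Delta\rangle_B/\epsilon_j|^t\le CM^{-t/2}(1+Z^k).\tag{13}$$
Indeed, if $a_B\ge1/M$, the term is at most $Z^tM^{-t/2}a_B^{1-t(1-\theta)}$ by (12). Otherwise it is at most $H^ta_B\le H^tM^{-t/2}a_B^{1-t/2}$. Both exponents of $a_B$ are positive, so (4) applies.

At the finest scale $i=I_j$, the same bound holds without averaging:
$$\frac1{|Q|}\int_{A_j\cap Q}|\Delta/\epsilon_j|^b\le CM^{-b/2}(1+Z^k).\tag{14}$$
To see this, note that $M\le C2^{2sI_j}$. So there is a polynomial $P$ of degree at most $\ell$ with
$$|\Delta-P|\le\Lambda r_Q^s\le C'\epsilon_jM^{-1/2}\quad\text{on }Q.$$
Put $y_0=(2C'+Z)M^{-1/2}$. For $y\ge y_0$ and either sign, let $B=\{x\in A_j\cap Q:\pm P(x)>y\epsilon_j\}$. On $B$ we have $\pm\Delta\ge y\epsilon_j/2$. Hence (12) gives
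$$a_B\le M^{-1}+(2y_0/y)^{1/(1-\theta)}.$$
Also $B$ is empty when $y>H+C'$. Integrate against $by^{b-1}dy$ and use $b<1/(1-\theta)$. This gives
$$|Q|^{-1}\int_{A_j\cap Q}|P/\epsilon_j|^b\le C(y_0^b+M^{-1}),$$
which implies (14).

**Step 4: the coarse part.** Let $u_j=\sum_{Q\in\mathcal D_j}\langle u\rangle_Q1_Q$. We split the test function as
$$u=u_0+\sum_{j=1}^J(u_j-u_{j-1})1_{U_j}+(u-u_J)1_{U_J}+\sum_{j<J}(u-u_j)1_{A_j}.\tag{15}$$
The constant $u_0$ integrates to zero against $\Delta$.

The first sum contributes at most $\sum_j\sum_{Q\in\mathcal D_j}\delta_Q|\Delta(U_j\cap Q)|$. By Lemma 4(b), the small cubes contribute at most $C\mathcal E$. By Lemma 4(c), (12) and (8), the large cubes contribute at most
$$C\tau\sum_{j=1}^J\ \sum_{Q\in\mathcal D_j\text{ large}}|Q|\gamma_Q\,(1+Z_{j,Q}^k)\le C\tau\bar D.$$
By Lemma 4(a) and (10), the term on $U_J$ contributes at most
$$C\mathcal E+C2^{-J(p+s)}\le C\mathcal E+C\tau.$$

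**Step 5: the fine part.** Fix $j<J$ and put $\mathcal E_j=\int_{A_j}\varrho^pm$. Let $F_i$ denote Lebesgue averaging over the cells of the sets $A_j\cap Q$, $Q\in\mathcal D_{j+i}$. Almost everywhere on $A_j$,
$$u-u_j=(F_0u-u_j)+\sum_{i=1}^{I_j}(F_iu-F_{i-1}u)+(u-F_{I_j}u).$$

*The first term.* For a cell $B$ of $A_j\cap Q$ with $Q\in\mathcal D_j$, Lemma 4(a) gives
$$|\langle u\rangle_B-\langle u\rangle_Q|\,|\Delta(B)|\le C\int_B\varrho^pm+C2^{-jp}|\Delta(B)|.$$
Sum over $B$ and $Q$, using (13) with $t=1$ and (8). The contribution is at most $C\mathcal E_j+C\tau X_{j,0}$.

*The middle terms.* Put $v=F_iu-F_{i-1}u$, $r=2^{-j-i}$ and $w=w_{j,i}$. By (5), (10) and $|\nabla u|^q\le\varrho^p$,
$$\epsilon_j\int_{A_j}|v/r|^q\le C\mathcal E_j.\tag{16}$$
Within $Q\in\mathcal D_{j+i}$, the function $v$ is constant on each set $B\cap B'$, where $B$ is a cell of $A_j\cap Q$ and $B'$ is a cell of $A_j\cap\hat Q$. These intersections belong to $\mathcal S(K)$. They satisfy (4), because $|B\cap B'|^\kappa\le|B|^{\kappa/2}|B'|^{\kappa/2}$.

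Let $\bar\Delta$ be obtained by averaging $\Delta$ over these intersections. Then $\int_{A_j}v\Delta=\int_{A_j}v\bar\Delta$. Young's inequality, together with $|\bar\Delta|\le H\epsilon_j$ and $b\le p$, gives
$$|v\bar\Delta|\le w\,\epsilon_j|v/r|^q+Cw^{1-p}\,r^p\epsilon_j\,|\bar\Delta/\epsilon_j|^b.$$
Integrate, using (16), (13) with $t=b$, and (9). The contribution is at most
$$Cw_{j,i}\,(\mathcal E_j+\tau X_{j,i}).$$

*The last term.* Take $v=u-F_{I_j}u$ and $i=I_j$. Estimate (16) still holds. The same argument applies with $\Delta$ in place of $\bar\Delta$ and (14) in place of (13), and gives the same bound.

Finally, sum over $i$ and $j$. We have $\sum_iw_{j,i}\le3$ and $\sum_j\mathcal E_j\le\mathcal E$. By (11), the last sum in (15) contributes at most $C\mathcal E+C\tau\bar D$. This proves (7). $\square$

## 7. The lower bound

The three lower rates are due to Niles-Weed and Berthet [8], who state them for Besov classes. We include the constructions for $\mathcal F$.

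We use the following consequence of the Varshamov–Gilbert and Fano bounds [12, Lemma 2.9 and Theorem 2.5]. Let $f_\omega\in\mathcal F$ be indexed by $\omega\in\{\pm1\}^N$, with $N\ge16$. Suppose that:

* $W_p(f_\omega,f_{\omega'})\ge\delta$ whenever $\omega$ and $\omega'$ differ in at least $N/8$ places;
* $n\,\mathrm{KL}(f_\omega,f_{\omega'})\le c_0N$ for all $\omega,\omega'$, where $c_0$ is a small absolute constant.

Then the minimax risk is at least $c\delta$.

In both constructions below, $h$ is small, $N\asymp h^{-d}$, and the bumps have supports in $\Omega$ at mutual distance at least $h$. Their Hölder norms are bounded by a constant $L_0(d,s)$.

*Separated bumps.* Fix a nonzero smooth bump $\zeta\ge0$, and a smooth density $\phi_0$ supported at distance at least $h$ from all the small bumps. For $0<t\le\frac12$, let
$$f_\omega=c_h\phi_0+h^s\sum_{a=1}^N\Big[(1+t\omega_a)\,\zeta\Big(\frac{x-x_a}h\Big)+(1-t\omega_a)\,\zeta\Big(\frac{x-y_a}h\Big)\Big].$$
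The normalizing constant $c_h\in[0,1]$ does not depend on $\omega$. Bounding KL by $\chi^2$ gives $\mathrm{KL}\le Ct^2h^{d+s}N$. Each differing coordinate forces mass at least $cth^{d+s}$ to move a distance at least $h$. So well-separated indices give $W_p^p\ge cth^{p+s}$.

Taking $t=\frac12$ and $h=cn^{-1/(d+s)}$ gives the rate $n^{-(1+s/p)/(d+s)}$. Taking $h$ fixed and $t=cn^{-1/2}$ gives $n^{-1/(2p)}$.

*Perturbations of the uniform density.* Fix a nonzero smooth bump $\chi$ with $\int\chi=0$ and $|\chi|\le\frac12$. Let
$$f_\omega=1+h^s\sum_{a=1}^N\omega_a\,\chi\Big(\frac{x-x_a}h\Big).$$
Here $\mathrm{KL}\le Ch^{d+2s}N$. The function $h\sum_a(\omega_a-\omega'_a)\chi((x-x_a)/h)$ is $C$-Lipschitz. Testing against it gives $W_p\ge W_1\ge ch^{1+s}$ for well-separated indices. Taking $h=cn^{-1/(d+2s)}$ gives the rate $n^{-(1+s)/(d+2s)}$.

This completes the proof of Theorem 1. $\square$
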